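\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,left=26mm,right=26mm,top=28mm,bottom=34mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathscr B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathscr U}
\newcommand{\cZ}{\mathscr Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\RG}{R\Gamma}
\newcommand{\Prism}{\mathbf{\Delta}}
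\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\cd}{cd}

\begin{document}

\title[Duality for the stack of prismatic $G$-displays]{Finiteness and Serre duality for the moduli stack of prismatic $G$-displays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group scheme over $\Z_p$ and $\mu$ a minuscule cocharacter. We study the moduli stack of prismatic $G$-$\mu$-displays, which for $G=\GL_h$ is the stack of $p$-divisible groups of given height and dimension. In general it is neither algebraic nor separated. We prove that its coherent cohomology nevertheless behaves like that of a smooth proper variety. For every $p$, all cohomology groups of all perfect complexes are finitely generated. If $G(W(\overline{\F}_p))$ has no element of order $p$, then Serre duality holds in dimension $\dim G+\dim G/P_\mu$, and the dualizing sheaf is the canonical bundle. For $\GL_h$ this condition means $p>h+1$, and it is necessary.

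As applications, we obtain a Lefschetz theorem for the basic locus, and we show that for $p>h+1$ the cohomology of the Morava stabilizer group with Lubin--Tate coefficients is the cohomology of the stack of all one-dimensional $p$-divisible groups of height $h$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Ito \cite{Ito1} developed prismatic $G$-$\mu$-displays as a substitute for $p$-divisible groups with $G$-structure, and established their descent theory. Gardner--Madapusi \cite{GM}, confirming a conjecture of Drinfeld \cite{Dr}, showed that the $F$-gauge version of these objects is classified by an inverse limit of smooth formal Artin stacks. Through these works and \cite{Ito2}, the local structure of this moduli stack is well understood. The present paper concerns its global geometry. We show that the two basic theorems on the coherent cohomology of smooth proper varieties, finiteness and duality, hold for it.

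\subsection{The stack of $p$-divisible groups}

Let $k=\overline{\F}_p$ and $W=W(k)$. We first state our results in the classical case. Let $\cB^{h,a}$ be the stack, on $W$-algebras in which $p$ is nilpotent, of $p$-divisible groups $X$ of height $h\geq1$ and dimension $a$. Its cotangent bundle is $\Omega=\omega_X\otimes\omega_{X^\vee}$, of rank $d=a(h-a)$. We put $\Omega^d=\bigwedge^d\Omega$.

\begin{thm}\label{intro:GL}
Let $e=h^2+a(h-a)$, and let $P$ be a perfect complex on $\cB^{h,a}$.
\begin{enumerate}
\item The $W$-module $H^i(\cB^{h,a},P)$ is finitely generated for every $i$.
\item If $p>h+1$, then $H^e(\cB^{h,a},\Omega^d)\simeq W$, and the cup product gives
\[
\RG(\cB^{h,a},P^\vee\otimes\Omega^d)[e]\overset{\sim}{\to}\RHom_W(\RG(\cB^{h,a},P),W).
\]
\item If $p\leq h+1$, then coherent sheaves on the special fiber of $\cB^{h,a}$ have cohomology in arbitrarily high degrees. In particular, no such duality holds.
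\end{enumerate}
\end{thm}

The duality is a property of the limit only: for $n\geq2$, the stack of $n$-truncated Barsotti--Tate groups has infinite cohomological dimension for every $p$.

Duality has the following consequence when $a=1$. Let $\Gamma$ be the automorphism group of the one-dimensional formal group of height $h$ over $k$, that is, the Morava stabilizer group. Let $E_0$ be the Lubin--Tate deformation ring, and let $E_{2j}$ be the module of sections of $\omega^j=\omega_X^{\otimes j}$ over $\Spf E_0$. The quotient $[\Spf E_0/\Gamma]$ is the formal neighborhood of a single point of $\cB^{h,1}$.

\begin{thm}[Theorem \ref{thm:LT}]\label{intro:LT}
Assume that $p>h+1$. For all $i,j\in\Z$, restriction to this neighborhood is an isomorphism
\[
H^i(\cB^{h,1},\omega^j)\overset{\sim}{\to}H^i_{\mathrm{cts}}(\Gamma,E_{2j}).
\]
\end{thm}

Up to extension of scalars to $W$, the right hand side is the $E_2$-term of the descent spectral sequence for the $K(h)$-local sphere.

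\subsection{The stack of prismatic $G$-$\mu$-displays}

Let $G\neq1$ be a reductive group scheme over $\Z_p$ with connected fibers. Let $\mu\colon\mathbb G_m\to G_W$ be a minuscule cocharacter, with parabolic subgroup $P_\mu$. We set
\[
g=\dim G,\qquad d=\dim G/P_\mu,\qquad e=d+g,
\]
where dimensions are those of the fibers. Let $\cB=\varprojlim_n\mathrm{BT}^{G,\mu}_n$ be the stack over $\Spf W$ constructed in \cite{GM}. Its objects are called \emph{apertures}. Over a perfectoid ring, or a complete regular local ring with perfect residue field, they are the prismatic $G$-$\mu$-displays of \cite{Ito1}. The stack $\cB$ has a cotangent bundle $\Omega$ of rank $d$. We consider the following condition:
\begin{equation}\tag{T}\label{T}
\text{the group $G(W)$ has no element of order $p$.}
\end{equation}
It holds whenever $G_{\Q_p}$ has a faithful representation of dimension less than $p-1$. For $\GL_h$ it is equivalent to $p>h+1$.

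Our main result applies to all types, including $E_6$ and $E_7$.

\begin{thm}[Theorems \ref{thm:finite}, \ref{thm:dualk} and \ref{thm:dualW}]\label{intro:main}
Let $P$ be a perfect complex on $\cB$.
\begin{enumerate}
\item The $W$-module $H^i(\cB,P)$ is finitely generated for every $i$.
\item Assume \eqref{T}. Then $\cB$ has cohomological dimension $e$, we have $H^e(\cB,\Omega^d)\simeq W$, and the cup product gives
\[
\RG(\cB,P^\vee\otimes\Omega^d)[e]\overset{\sim}{\to}\RHom_W(\RG(\cB,P),W).
\]
Moreover $\Ext^{e-i}(\cF,\Omega^d)\simeq H^i(\cB_k,\cF)^\vee$ for every quasi-coherent sheaf $\cF$ on the special fiber $\cB_k$.
\end{enumerate}
\end{thm}

Theorem \ref{intro:GL} follows from this, \cite[Theorem A]{GM} and Proposition \ref{prop:sharp}.

For a geometric point $X$ of $\cB_k$, let $\fg_\lambda$ be the part of slope $\lambda$ of its adjoint isocrystal, and put
\begin{equation}\label{eq:delta}
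\delta(X)=\sum_{\lambda>0}(1+\lambda)\dim\fg_\lambda.
\end{equation}
This integer vanishes exactly when $X$ is basic. Let $\delta$ be its minimum on the non-basic points. We have $\delta\geq2$, and $\delta\geq h$ for $\GL_h$.

\begin{cor}[Corollary \ref{cor:lef}]
Assume \eqref{T}. For a vector bundle on $\cB_k$, restriction to the formal completion along the basic locus is bijective on $H^i$ for $i\leq\delta-2$, and injective for $i=\delta-1$.
\end{cor}

Let us describe the proof of Theorem \ref{intro:main}. By Fargues's theorem, the generic fiber of $\cB$ agrees, up to points of higher rank, with the quotient $Y=[\Fl/G(\Z_p)]$ of a flag variety. Finiteness and Poincar\'e duality hold for $\cO^+/p$-modules on $Y$, by the work of Mann and Lazard. The problem is to transfer them to $\cB$ without losing any torsion. We push $\cO^+/p$ forward to an algebra $\cA$ on $\cB$. This algebra is dualizable in the almost sense, and the fiber of its unit has Tor-amplitude in positive degrees. Descent along $\cA$ then gives finiteness.

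For duality, we first bound the cohomological dimension of $\cB$ by analyzing the non-reduced automorphism group schemes of displays. This produces an abstract dualizing complex $D$, and Poincar\'e duality on $Y$ becomes the equation $\cA^\vee\otimes D\simeq\cA[2d+g]$. We solve this equation for $D$. The point is that $D$ is defined over $k$, whereas the unwanted part of $\cA$ is killed by $\zeta_p-1$.

\subsection{Motivation and previous work}

Integral canonical models of Shimura varieties are formally \'etale over $\cB$; see \cite{IKY} and \cite{MY}. Automorphic vector bundles, Hasse invariants, Newton strata and central leaves all come from $\cB$. It is therefore natural to ask whether $\cB$ itself has the cohomological properties of a compact Shimura variety. Theorem \ref{intro:main} says that it does, with the dimension raised by $\dim G$. As far as we know, neither part was known for the stack of $p$-divisible groups of general height and dimension.

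The closest earlier results concern the formal stack $[\Spf E_0/\Gamma]$. Gross--Hopkins duality \cite{GH} is the local counterpart there of our duality theorem. Barthel--Schlank--Stapleton--Weinstein \cite{BSSW} computed $H^*_{\mathrm{cts}}(\Gamma,E_0)$ up to torsion by passing to the generic fiber. Recently, finite generation of the homotopy groups of the $K(h)$-local sphere, and a filtered form of chromatic splitting for $p>h+1$, were announced in \cite{OA1} and \cite{OA2}. Moduli of $p$-divisible groups are used to study chromatic splitting in \cite{BMR}. Theorems \ref{intro:GL} and \ref{intro:LT} give algebraic statements of this kind (Remark \ref{rem:chromatic}), and we claim no novelty for those consequences.

Several ideas in the proof have earlier sources. The classification of $p$-divisible groups by points of a flag variety is due to Scholze--Weinstein \cite{SW13}, and Scholze \cite{Sch18} deduced finiteness theorems from the properness of a period space. Faltings \cite{Fa} and Zavyalov \cite{Za} derive duality on a generic fiber from coherent duality on a proper formal model. We argue in the opposite direction. The slope filtration on automorphism groups follows Caraiani--Scholze \cite[Section 4.2]{CS}.

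\subsection{Outline of this paper}

In Section \ref{sec:prelim}, we recall the results of \cite{GM} and \cite{Ito1} that we need, and construct a formally \'etale covering of $\cB$. Section \ref{sec:cd} treats automorphism groups and cohomological dimension. In Section \ref{sec:generic}, we study the generic fiber and the algebra $\cA$. The main theorem is proved in Section \ref{sec:main}, and the applications are given in Section \ref{sec:app}.

\subsection*{Notation}

Tensor products and duals $(-)^\vee$ of complexes are derived. We write $\cH^i$ for cohomology sheaves. For an affine group scheme $A$ over a field, $\cd(A)$ is the cohomological dimension of $A$ with respect to all its representations. A profinite group is also viewed as a constant affine group scheme. We put $K=G(\Z_p)$. Since $G_W$ contains a nontrivial split torus, \eqref{T} implies that $p$ is odd.

\section{Preliminaries on the moduli stack}\label{sec:prelim}

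\subsection{Apertures and displays}

We write $\cB_n=\mathrm{BT}^{G,\mu}_n$, and $X_n$ for the image in $\cB_n$ of an object $X$ of $\cB$.

\begin{thm}[{\cite[Theorems D and G]{GM}}]\label{thm:GM}
\
\begin{enumerate}
\item Each $\cB_n$ is a quasi-compact smooth formal Artin stack over $\Spf W$ with affine diagonal. The maps $\cB_{n+1}\to\cB_n$ are smooth and surjective.
\item There is a vector bundle $T$ of rank $d$ on $\cB$ with the following property. For a square-zero extension $S'\to S$ with kernel $J$, the lifts of $X\in\cB(S)$ to $S'$ form a torsor under $T_X\otimes_SJ$. For $X\in\cB(k)$ and $n\geq1$, truncation identifies $T_X$ with the set of isomorphism classes of deformations of $X_n$ over $k[\epsilon]/\epsilon^2$.
\end{enumerate}
\end{thm}

The assertion about $\cB$ is obtained from that about the $\cB_n$ by passing to the limit. We put $\Omega=T^\vee$.

Over quasisyntomic rings, apertures are the prismatic $G$-$F$-gauges of type $\mu$ of \cite[Definition 8.2.5]{Ito1}; see \cite{GM} and \cite{IKY}. The conventions for $\mu$ in these references may differ by a sign or a Frobenius twist, which is immaterial here. Recall that a $G$-Breuil--Kisin module over a prism $(A,I)$ is a $G$-torsor $\mathcal P$ over $A$ with an isomorphism $\phi^*\mathcal P[1/I]\simeq\mathcal P[1/I]$.

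\begin{thm}[{\cite[Propositions 5.3.8 and 8.2.11, Corollary 8.2.12]{Ito1}}]\label{thm:Ito}
Let $S$ be a quasiregular semiperfectoid $W$-algebra with initial prism $\Prism_S$. There is a natural fully faithful functor from $\cB(S)$ to the groupoid of $G$-Breuil--Kisin modules of type $\mu$ over $\Prism_S$. It is an equivalence if $S$ is perfectoid.
\end{thm}

In what follows, $\kappa$ denotes an algebraically closed field containing $k$, and $\sigma$ is the Frobenius of $W(\kappa)$. By Theorem \ref{thm:GM} (1), every object of $\cB_n(\kappa)$ lifts to $\cB(\kappa)$.

\begin{lem}\label{lem:det}
There is an integer $n_0\geq1$ such that, for every $\kappa$, an object $X\in\cB(\kappa)$ is determined up to isomorphism by $X_{n_0}$.
\end{lem}

\begin{proof}
An object of $\cB(\kappa)$ is given by an element $x\in G(W(\kappa))$, and is determined by $x\sigma(\mu(p))$ up to $\sigma$-conjugation by $G(W(\kappa))$. Two objects with isomorphic $n$-truncations can be given by elements congruent modulo $p^n$, because the display group surjects onto its truncation. Hence, for a fixed $\kappa$, the assertion is Vasiu's boundedness principle \cite[Main Theorem A]{Va}.

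Choose $n_0$ which works for $k$. For $n\geq n_0$, let $U\to\cB_{n,k}$ be a smooth atlas of finite type. The pairs of points of $U$ which are isomorphic at level $n$, and those which are isomorphic at level $n_0$, form two constructible subsets of $U\times U$ with the same $k$-points. These subsets are equal. So over any $\kappa$, the object $X_{n_0}$ determines every $X_n$, and hence $X$.
\end{proof}

\subsection{A formally \'etale covering}

\begin{prop}\label{prop:chart}
There are a $W$-algebra $R$ and a map $u\colon\Spf R\to\cB$ with the following properties.
\begin{enumerate}
\item $R$ is the $p$-adic completion of $\varinjlim_{n\geq n_0}R_n$, where each $R_n$ is $p$-completely \'etale over $W[t_1^{\pm1},\dotsc,t_d^{\pm1}]$, and $u$ is the limit of smooth surjections $\Spf R_n\to\cB_n$.
\item The Kodaira--Spencer map $u^*\Omega\to\widehat\Omega^1_{R/W}$ is an isomorphism.
\item The base change of $u$ along any $\Spec S\to\cB$ is of the form $\Spec S'\to\Spec S$, where $S'$ is faithfully flat over $S$, $\Omega^1_{S'/S}=0$, and the relative Frobenius of $S/p\to S'/p$ is bijective.
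\end{enumerate}
\end{prop}

\begin{proof}
A map from a smooth formal scheme to the smooth stack $\cB_n$ is smooth at a closed point if and only if it is surjective on first order deformations there. By Theorem \ref{thm:GM} (2), the space of these deformations has dimension $d$ and is independent of $n$. Slicing a smooth atlas at each closed point and using quasi-compactness, we find a smooth surjection $\Spf R_{n_0}\to\cB_{n_0}$ with $R_{n_0}$ as in (1). Since $\cB_{n+1}\to\cB_n$ is smooth and surjective, we can choose successively $p$-completely \'etale coverings $R_n\to R_{n+1}$ and compatible maps $\Spf R_{n+1}\to\cB_{n+1}$. These maps are smooth by the above criterion. They are surjective by Lemma \ref{lem:det}, as every $k$-point of $R_{n_0}$ extends to $R$. This gives (1).

The map in (2) is bijective at every $k$-point. Its degeneracy locus in $\Spec R/p$ comes from some $\Spec R_n/p$, so it would have a $k$-point if it were nonempty. This gives (2).

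By (1) and the affineness of the diagonals, the base change in (3) is affine, and $S'$ is a filtered colimit of smooth faithfully flat $S$-algebras. By Theorem \ref{thm:GM} (2), the $S$-derivations of $S'$ are the derivations of $R$ with zero Kodaira--Spencer class. Hence $\Omega^1_{S'/S}=0$ by (2). The Cartier isomorphism passes to filtered colimits of smooth algebras, and in degree zero it now says that the relative Frobenius is bijective.
\end{proof}

Let $\Spf R^{(\bullet)}$ be the \v Cech nerve of $u$, with $R^{(0)}=R$. Each $R^{(n)}$ is the completion of a filtered colimit of $p$-completely smooth $W$-algebras. Each of the $n+1$ projections $R\to R^{(n)}$ has the properties in (3) modulo every power of $p$.

\subsection{Quasi-coherent sheaves}

For a $W$-algebra $\Lambda$ in which $p$ is nilpotent, flat descent describes the quasi-coherent derived category of $\cB_\Lambda$ as
\[
D(\cB_\Lambda)=\varprojlim D(R^{(\bullet)}\otimes_W\Lambda).
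\]
It has a left complete $t$-structure, and $\RG$ is computed by totalization. A perfect complex $P$ on $\cB$ is a compatible system of perfect complexes $P_m$ on the $\cB_{W/p^m}$, and $\RG(\cB,P)=R\varprojlim_m\RG(\cB_{W/p^m},P_m)$. A sheaf on $\cB_k$ is called \emph{coherent} if it is finitely presented. Coherent sheaves are perfect, since $R/p$ is a filtered colimit of regular rings along flat maps.

\begin{lem}\label{lem:coh}
Every quasi-coherent sheaf on $\cB_k$ is a filtered colimit of coherent sheaves.
\end{lem}

\begin{proof}
Let $\pi_n\colon\cB_k\to\cB_{n,k}$ be the projection and $\cF$ a quasi-coherent sheaf. For a flat map $\Spec S\to\cB_{n,k}$, the module $(\pi_{n*}\cF)(S)$ is the equalizer of the sections of $\cF$ over the affine schemes $\Spec (R^{(i)}/p)\times_{\cB_{n,k}}\Spec S$ for $i=0,1$. In particular $\pi_{n*}\cF$ is quasi-coherent. Take $S=R/p$ and pass to the colimit over $n$. The fiber products become fiber products over $\cB_k$, so descent gives $\varinjlim_n\pi_n^*\pi_{n*}\cF=\cF$. Finally, $\pi_{n*}\cF$ is a filtered colimit of coherent sheaves because $\cB_{n,k}$ is noetherian.
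\end{proof}

\begin{lem}\label{lem:gen}
Suppose that $\cB_k$ has finite cohomological dimension for quasi-coherent sheaves. Then $\RG(\cB_k,-)$ commutes with colimits. If $M\in D(\cB_k)$ satisfies $\RG(\cB_k,P\otimes M)=0$ for all perfect $P$, then $M=0$.
\end{lem}

\begin{proof}
By left completeness, there is an integer $c$ such that $H^i(\cB_k,M)=H^i(\cB_k,\tau^{\geq i-c}M)$ for all $M$ and $i$. Totalization commutes with direct sums of uniformly bounded below objects, so the first assertion follows. By Lemma \ref{lem:coh}, the hypothesis on $M$ then extends to all quasi-coherent sheaves $P$. Taking $P=u_*\cO$ gives $u^*M=0$.
\end{proof}

\section{Automorphism groups and cohomological dimension}\label{sec:cd}

\subsection{Automorphism group schemes}

For a $p$-divisible group $H$ over $\kappa$, let $T_pH=\varprojlim H[p^n]$, viewed as an affine group scheme.

\begin{lem}\label{lem:Tate}
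We have $H^*(T_pH,\kappa)=\bigwedge^*\Lie H^\vee$, functorially in $H$. Every closed subgroup $A\subset T_pH$ satisfies $\cd(A)\leq\dim H^\vee$.
\end{lem}

\begin{proof}
By Cartier duality, representations of $T_pH$ are discrete modules over $\varprojlim\cO(H^\vee[p^n])$, and the trivial representation is the residue field at the origin. Cohomology is therefore $\Ext^*(\kappa,-)$ over the completed local ring of $H^\vee$, which is regular of dimension $\dim H^\vee$. This proves both assertions for $T_pH$. The quotient $T_pH/A$ is an affine group scheme, so induction from $A$ is exact, and Shapiro's lemma applies.
\end{proof}

Let $X\in\cB(\kappa)$ and $L=W(\kappa)[1/p]$. The $G$-Breuil--Kisin module of $X$ is given by an element $b\in G(L)$. Let $\bigoplus_s\fg_s$ be the slope decomposition of $(\Lie G_L,\mathrm{Ad}(b)\sigma)$. The slopes lie in $[-1,1]$ because $\mu$ is minuscule, and $\dim\fg_s=\dim\fg_{-s}$ because $G$ is reductive.

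\begin{prop}\label{prop:aut}
Let $A$ be the automorphism group scheme of $X$.
\begin{enumerate}
\item $A$ is an inverse limit of finite group schemes. Its group of components is the compact $p$-adic Lie group $A(\kappa)\subset G(W(\kappa))$, which has dimension $\dim\fg_0$.
\item The identity component satisfies $\cd(A^\circ)\leq\sum_{\lambda>0}(1-\lambda)\dim\fg_\lambda$. It is trivial if $X$ is basic.
\item If \eqref{T} holds, then $\cd(A)\leq g-\delta(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:det}, $X$ comes from a $\kappa$-point of $R$. So $A$ is a closed subscheme of $\Spec\kappa\times_{\cB}\Spf R$, which is affine and perfect by Proposition \ref{prop:chart} (3). Thus the coordinate ring of any closed subgroup of $A$ or $A\times A$ is semiperfect. It is also a filtered union of finitely generated Hopf algebras, which are local complete intersections. Hence it is quasiregular semiperfect. For any quasiregular semiperfect $\kappa$-algebra $S$, Theorem \ref{thm:Ito} gives
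\begin{equation}\label{eq:aut}
A(S)=\{\,\gamma\in G(\Prism_S)\mid \gamma=b\,\phi(\gamma)\,b^{-1}\,\}.
\end{equation}

(1) By \eqref{eq:aut}, we have $A(\kappa)=J_b(\Q_p)\cap G(W(\kappa))$, where $J_b$ is the $\sigma$-centralizer of $b$. This is a compact $p$-adic Lie group of dimension $\dim\fg_0$. By the Dieudonn\'e--Manin classification, it does not change when $\kappa$ is enlarged. So every finite type quotient of $A$ is finite. Applying \eqref{eq:aut} to the perfect ring $\cO(A_{\mathrm{red}})$ shows that the bijection from $\pi_0(A)$ to this Lie group is continuous, hence a homeomorphism.

(2) Let $N$ be an isoclinic isocrystal over $L$, and put $N(S)=(N\otimes_L\Prism_S[1/p])^{\phi=1}$. If the slope of $N$ is positive, then $N(S)=0$, since $\Prism_S$ is $p$-torsion free and $p$-adically separated. If the slope is $-\lambda\in[-1,0]$, then the full faithfulness of the prismatic Dieudonn\'e functor \cite[Theorem 4.74]{ALB} gives
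\begin{equation}\label{eq:BC}
N(S)=(T_pH)(S)[1/p]
\end{equation}
functorially in $S$. Here $H$ is a $p$-divisible group over $\kappa$ of height $\dim N$ and dimension $\lambda\dim N$.

Take $S=\cO(A^\circ)$, a local ring whose maximal ideal is a nil ideal, and let $\gamma$ be the universal element. In a faithful representation $Q$ of $G_{\Q_p}$, it is a Frobenius invariant element of $\End(Q_L)\otimes\Prism_S[1/p]$. Its components of positive slope vanish. Its component of slope zero is constant by \eqref{eq:BC}, so it is the identity. Hence $\gamma$ belongs to the unipotent subgroup of $G_L$ with Lie algebra $\bigoplus_{\lambda>0}\fg_{-\lambda}$, and
\[
\log\gamma\in\bigoplus_{i=1}^r\fg_{-\lambda_i}(S),
\]
where $0<\lambda_1<\dots<\lambda_r\leq1$ are the positive slopes. Let $H_i$ correspond to $\fg_{-\lambda_i}$ as in \eqref{eq:BC}.

We construct closed subgroups $A^\circ=A_1\supset\dots\supset A_{r+1}$ such that the first $i-1$ components of $\log\gamma$ vanish on $A_i$. Given $A_i$, a suitable $p$-power multiple of the $i$-th component lies in $(T_pH_i)(\cO(A_i))$, and so defines a map $A_i\to T_pH_i$. It is a homomorphism, by the Campbell--Hausdorff formula over $A_i\times A_i$. Let $A_{i+1}$ be its kernel. On $A_{r+1}$ we have $\gamma=1$, so $A_{r+1}$ is trivial by \eqref{eq:aut}. Now (2) follows from Lemma \ref{lem:Tate} and the Hochschild--Serre spectral sequence.

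(3) The group $G(W(\kappa))$ has no element of order $p$. Indeed, suppose that $x^p=1$ and $x\not\equiv1\bmod p^m$. By the Nullstellensatz, these two conditions can be satisfied in $G(W/p^n)$ for every $n\geq m$. Greenberg's approximation theorem \cite{Gr} then gives an element of order $p$ in $G(W)$. Consequently $\cd(\pi_0A)=\dim\fg_0$ by \cite{La} and \cite{Se}. Since $g=\dim\fg_0+2\sum_{\lambda>0}\dim\fg_\lambda$, adding the bound in (2) gives $g-\delta(X)$.
\end{proof}

\subsection{Cohomological dimension}

By an open or closed substack of $\cB_k$, we always mean the inverse image of one in $\cB_{n,k}$ for some $n$.

\begin{prop}\label{prop:cd}
Assume \eqref{T}. Let $\cU\subset\cB_k$ be a nonempty open substack, and let $\delta(\cU)$ be the minimum of $\delta(X)$ over its geometric points. Then $H^i(\cU,\cF)=0$ for every quasi-coherent sheaf $\cF$ and every $i>e-\delta(\cU)$. In particular, $\cB_\Lambda$ has cohomological dimension at most $e$ for every $W$-algebra $\Lambda$ in which $p$ is nilpotent.
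\end{prop}

\begin{proof}
Put $c=g-\delta(\cU)$, and let $\cU$ come from $\cU_n\subset\cB_{n,k}$ with $n\geq n_0$. By generic smoothness and \cite[Tag 06RC]{SP}, the stack $\cU_n$ has a finite stratification in which each stratum $\cZ_n$ is smooth of some pure codimension $r$, and is a gerbe over a smooth affine $k$-scheme $S$ of some pure dimension $s$. The inverse image of $\cZ_n$ in $\Spec R_n/p$ has dimension $d-r$ and surjects onto $S$. Therefore $r+s\leq d$.

Let $\cZ\subset\cB_k$ be the inverse image of $\cZ_n$. It is flat over $S$. For $x\in S(\kappa)$, the fiber $\cZ_x$ is an inverse limit of smooth stacks of finite type over $\kappa$. By Lemma \ref{lem:det}, each of them has a single isomorphism class of $\kappa$-points. If $X\in\cZ_x(\kappa)$, the map from $\Spec\kappa$ to each of these stacks is thus affine, surjective and, by generic flatness, flat. Passing to the limit, we obtain
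\begin{equation}\label{eq:gerbe}
\cZ_x=B\Aut(X).
\end{equation}

Let $\cF'$ be a quasi-coherent sheaf on $\cZ$, and put $M=\RG(\cZ,\cF')\in D(\cO(S))$. As $S$ is regular, $\kappa$ has finite Tor-dimension over $\cO(S)$. So
\[
M\otimes_{\cO(S)}\kappa=\RG(\cZ_x,\cF'\otimes_{\cO(S)}\kappa),
\]
and this lies in degrees $\leq c$ by Proposition \ref{prop:aut} (3). Tensor $M$ with the minimal injective resolution of $\cO(S)$. This resolution has length $s$, and its terms are filtered colimits of iterated extensions of residue fields. It follows that $M$ lies in degrees $\leq c+s$.

Finally, $\RG(\cU,\cF)$ has a finite filtration whose graded pieces are the cohomology complexes with supports in the strata $\cZ$. Since $\cZ$ is locally defined by $r$ equations, the local cohomology sheaves of $\cF$ along $\cZ$ lie in degrees $\leq r$. Each is a filtered colimit of iterated extensions of quasi-coherent sheaves on $\cZ$. So each graded piece lies in degrees $\leq r+s+c\leq d+c$. The last assertion follows by filtering a sheaf on $\cB_\Lambda$ by powers of $p$.
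\end{proof}

\begin{prop}\label{prop:sharp}
Suppose that some $X\in\cB(k)$ has an automorphism of order $p$. Then for every $i\geq0$ there is a coherent sheaf $\cF$ with $H^i(\cB_k,\cF)\neq0$. The hypothesis is satisfied for $\cB^{h,a}$ whenever $p\leq h+1$.
\end{prop}

\begin{proof}
The map $f\colon B(\Z/p)\to\cB_k$ is affine, since its base change to an affine scheme is the quotient of an affine scheme by a free action of $\Z/p$. Thus $H^i(\cB_k,f_*\cO)=H^i(\Z/p,k)\neq0$, and we apply Lemma \ref{lem:coh}.

Let $p\leq h+1$ and $a'=\min(a,p-1)$. The Dieudonn\'e module $\Z_p[\zeta_p]\otimes W$ with Frobenius $(\zeta_p-1)^{a'}\otimes\sigma$ has height $p-1$, dimension $a'$, and an automorphism of order $p$. Adding copies of $\mu_{p^\infty}$ and $\Q_p/\Z_p$ gives the required $X$.
\end{proof}

Serre duality in any dimension $e'$ would force $H^i(\cB_k,\cF)=0$ for $i>e'$, so it fails in this situation.

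\section{The generic fiber}\label{sec:generic}

Let $C$ be the completed algebraic closure of $W[1/p]$, and let $\fm\subset\cO_C$ be the maximal ideal. We fix compatible $p$-power roots of unity, and put
\[
\varpi=\zeta_p-1,\qquad V_m=\cO_C/p^m,\qquad V=V_1.
\]
Almost mathematics is taken with respect to $\fm$. We write $D(\cB_{V_m})^a=\varprojlim D(R^{(\bullet)}\otimes V_m)^a$ for the almost category. The functor $M\mapsto\fm\otimes_{\cO_C}M$ embeds it in $D(\cB_{V_m})$. An $\cO_C$-module $M$ is \emph{almost finitely generated} if, for every $\epsilon\in\fm$, some finitely generated submodule contains $\epsilon M$. Such modules form a Serre subcategory; see \cite[Section 2]{Sch13}.

\subsection{Descent to the flag variety}

Let $\Fl$ be the flag variety of $G_C$ which parametrizes Hodge--Tate filtrations of type $\mu$. It is smooth, projective and connected of dimension $d$. We view it as a diamond, and consider the v-stack
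\[
Y=[\Fl/K]
\]
over $\Spd C$. For an affinoid perfectoid space $\Spa(A,A^+)$ over $C$, the groupoid $Y(A,A^+)$ does not depend on $A^+$, and we denote it by $Y(A)$. It is the groupoid of $G$-shtukas with one leg at the untilt $A$, bounded by $\mu$; see \cite[Proposition 2.5.1]{PR} and \cite[Proposition 19.4.2]{SW20}. By Theorem \ref{thm:Ito}, we get a natural functor
\begin{equation}\label{eq:real}
\cB(A^\circ)\to Y(A).
\end{equation}
It is an equivalence if $A$ is an algebraically closed field. This is Fargues's theorem \cite[Theorem 14.1.1]{SW20} with $G$-structure; see \cite[Example 5.7.3]{Ito1} and \cite[Section 5.1]{Ito2}.

Let $Z^n$ be the v-sheaf $(A,A^+)\mapsto\Hom_W(R^{(n)},A^\circ)$. It is important to use $A^\circ$ here rather than $A^+$, because $\cB$ is not separated.

\begin{prop}\label{prop:cover}
The map $Z^0\to Y$ is a v-covering, and its \v Cech nerve is $Z^\bullet$.
\end{prop}

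\begin{proof}
For the second assertion, it suffices to show that \eqref{eq:real} is fully faithful. Let $\mathcal P,\mathcal P'$ be $G$-Breuil--Kisin modules of type $\mu$ over $W(A^{\flat\circ})$. An isomorphism of the associated $K$-torsors is the same as a Frobenius equivariant isomorphism $\alpha$ from $\mathcal P$ to $\mathcal P'$ over $W(A^\flat)$; see \cite[Theorem 8.5.3]{KL}. Suppose that it is an isomorphism in $Y(A)$. By the case of fields, $\alpha$ is defined over $W(\cO_{C'}^\flat)$ at each geometric point $A\to C'$ of rank one. An element of $W(A^\flat)$ with this property lies in $W(A^{\flat\circ})$. Since the scheme of isomorphisms from $\mathcal P$ to $\mathcal P'$ is affine, $\alpha$ is defined over $W(A^{\flat\circ})$. Uniqueness and compatibility with Frobenius can be checked in $W(A^\flat)$.

For the first assertion, let $y\in Y(A)$. Passing to a v-covering, we may assume that $\Spa(A,A^+)$ is a product of geometric points, so that $A^\circ=\prod_{i\in I}\cO_{C_i}$. We are free to enlarge the $C_i$. Each $y_i\in Y(C_i)$ comes from $\cB(\cO_{C_i})$. The base change of $u$ to $\cO_{C_i}$ is a nonempty flat affine formal scheme, so it has a point after we enlarge $C_i$. These points define $z\in Z^0(A)$, whose image $y'\in Y(A)$ is isomorphic to $y$ over each $C_i$.

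The space $\Spa(A,A^+)$ is strictly totally disconnected, so $y$ and $y'$ lift to $\Fl(A)$. Then $y_i=\gamma_iy_i'$ with $\gamma_i\in K$. As $K$ is compact, $(\gamma_i)$ extends to a continuous map $\gamma$ from $\pi_0\Spa(A,A^+)=\beta I$ to $K$. Since $A\to\prod C_i$ is injective and $\Fl$ is separated, we have $y=\gamma y'$.
\end{proof}

\subsection{The algebra $\cA$}

We put $\cA_m^{(n)}=\RG(Z^n,\cO^\circ/p^m)$, the cohomology being taken in the v-topology. This is a cosimplicial commutative algebra over $R^{(\bullet)}\otimes V_m$. The sheaves $\cO^\circ$ and $\cO^+$ are almost equal.

\begin{prop}\label{prop:A}
The $\cA_m^{(n)}$ define a commutative algebra $\cA_m$ in $D(\cB_{V_m})^a$ such that $\RG(\cB_{V_m},\cA_m)=\RG(Y,\cO^+/p^m)$. It has the following properties in the almost category.
\begin{enumerate}
\item There is a decomposition
\[
u^*\cA_m\simeq\Bigl(\bigoplus_{j=0}^d{\textstyle\bigwedge^j}(R\otimes V_m)^{\oplus d}[-j]\Bigr)\oplus\cJ
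\]
in which the unit is the inclusion of the summand $j=0$. Here $\cJ$ is a complex of free modules in degrees $[0,d]$ on which $\varpi$ is homotopic to zero.
\item $\cA_m$ is dualizable.
\item $\varpi\cH^d(\cA_m)\simeq\Omega^d\otimes_W\varpi V_m$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose one of the projections $R\to R^{(n)}$, and use it to view the $t_i$ as units of $B=R^{(n)}\widehat\otimes_W\cO_C$. Let $B_\infty$ be the completion of $B[t_1^{1/p^\infty},\dotsc,t_d^{1/p^\infty}]$. It is $p$-torsion free, and Frobenius induces $B_\infty/p^{1/p}\simeq B_\infty/p$ by Proposition \ref{prop:chart}. Thus $B_\infty[1/p]$ is perfectoid, and $B_\infty$ is almost its ring of power-bounded elements. The choices of compatible roots of the $t_i$ form a $\Z_p^d$-torsor over $Z^n$, represented by an affinoid perfectoid space with ring $B_\infty[1/p]$. Hence we have almost isomorphisms
\begin{equation}\label{eq:koszul}
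\cA_m^{(n)}\simeq\RG(\Z_p^d,B_\infty/p^m)\simeq\bigoplus_{(z_i)\in\mu_{p^\infty}(C)^d}\mathrm{Kos}(B/p^m;z_1-1,\dotsc,z_d-1),
\end{equation}
where the Koszul complexes are placed in degrees $[0,d]$. This shows that $\cA_m^{(n)}$ is almost the base change of $\cA_m^{(0)}$ along each projection. So $\cA_m$ is defined, and Proposition \ref{prop:cover} identifies its cohomology.

The summand of \eqref{eq:koszul} with all $z_i=1$ is the exterior algebra. Each $z_i-1$ is homotopic to zero on the corresponding Koszul complex, and divides $\varpi$ if $z_i\neq1$. This proves (1). Moreover, a given $\epsilon\in\fm$ is homotopic to zero on all but finitely many summands, and every summand is perfect. So for every complex $N$, the cone of $(u^*\cA_m)^\vee\otimes N\to\RHom(u^*\cA_m,N)$ is almost zero. This proves (2), as dualizability can be checked on the covering.

For a unit $f\in B$, let $[f]\in H^1(\cA^{(n)}_m)$ be its Kummer class. The classes $[t_i]$ are the standard generators of the exterior algebra in \eqref{eq:koszul}. Thus multiplication by $[t_1]\cdots[t_d]$ gives an almost isomorphism $R^{(n)}\otimes\varpi V_m\to\varpi H^d(\cA^{(n)}_m)$. It remains to compute the descent datum.

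By \cite[Theorem 8.3 and Section 8.2]{BMS}, a $p$-completely smooth $\cO_C$-algebra carries a functorial linear map from its module of differentials to $H^1(\cO^+)$ of its generic fiber. Suitably normalized, this map sends $d\log f$ to $\varpi[f]$. Passing to the colimit, we get such a map $\Omega^1_{(B/p^m)/V_m}\to H^1(\cA_m^{(n)})$. Take $n=1$, let $t_i$ and $t_i'$ be the two systems of coordinates, and write $d\log t_i'=\sum_j a_{ij}\,d\log t_j$. Then $\varpi[t_i']=\sum_ja_{ij}\varpi[t_j]$. Substituting one factor at a time, we find
\[
\varpi[t'_1]\cdots[t'_d]=\det(a_{ij})\,\varpi[t_1]\cdots[t_d].
\]
By Proposition \ref{prop:chart} (2), $\det(a_{ij})$ is the descent datum of $\Omega^d$. This proves (3).
\end{proof}

We write $\cA=\cA_1$.

\subsection{Finiteness and duality on the generic fiber}

We use Mann's categories $\mathcal D(S)=\mathcal D^a_\square(\cO^+_S/p)$ of solid almost modules on small v-stacks $S$ over $\Spd C$. We need the following results \cite[Theorems 1.2.1, 1.2.4--1.2.6 and 1.2.8]{Ma}.
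\begin{itemize}
\item The categories $\mathcal D(S)$ satisfy v-hyperdescent. If $S=\Spa(A,A^+)$ is totally disconnected, then $\mathcal D(S)$ contains $D(A^+/p)^a=D(A^\circ/p)^a$ as the full monoidal subcategory of discrete objects.
\item For $f\colon\Fl\to\Spd C$ and its base changes, $f_*$ satisfies base change and the projection formula, and has the right adjoint $f^*(d)[2d]$.
\end{itemize}
We ignore Tate twists. If $\cE\in\mathcal D(\Fl)$ is dualizable, it follows that $\underline{\Hom}(f_*\cE,N)=f_*(\cE^\vee)[2d]\otimes N$ for all $N$. In other words,
\begin{equation}\label{eq:mann}
f_*\cE\text{ is dualizable, with dual }f_*(\cE^\vee)[2d].
\end{equation}
We also use the primitive comparison theorem \cite[Theorem 5.1]{Sch13}, which gives an almost isomorphism $\RG(\Fl,\Z/p^m)\otimes_{\Z_p}\cO_C\simeq\RG(\Fl,\cO^+/p^m)$.

\begin{lem}\label{lem:laz}
Let $N,N'$ be bounded below complexes of smooth $V[K]$-modules.
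\begin{enumerate}
\item If all $H^i(N)$ are almost finitely generated, then so are all $H^i(K,N)$.
\item Suppose that $K$ has no element of order $p$. Then $H^g(K,\Z/p^m)\simeq\Z/p^m$, and $K$ has cohomological dimension $g$. If an equivariant pairing $N\otimes N'\to V$ induces an almost isomorphism $N'\to\RHom_V(N,V)$, then the cup product induces an almost isomorphism
\[
\RG(K,N')[g]\to\RHom_V(\RG(K,N),V).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The ring $\Lambda=\F_p[[K]]$ is noetherian, so $\F_p$ has a resolution $Q$ by finitely generated projective modules. We have $\RG(K,N)=\Hom_\Lambda(Q,N)$, which gives (1). In (2), $K$ is a Poincar\'e duality group of dimension $g$ at $p$, by \cite[V.2.5.8]{La} and \cite{Se}. Its orientation character is the determinant of the adjoint action, which is trivial as $G$ is connected and reductive. So we may take $Q$ bounded, and the cap product with the fundamental class gives $\RG(K,N')[g]\simeq Q\otimes_\Lambda N'$. The latter is almost isomorphic to $Q\otimes_\Lambda\RHom_V(N,V)=\RHom_V(\Hom_\Lambda(Q,N),V)$.
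\end{proof}

\begin{prop}\label{prop:Y}
The following statements hold in the almost category.
\begin{enumerate}
\item $H^0(\cB_V,\cA)=V$. If $M\in D(\cB_V)^a$ is dualizable and of finite Tor-amplitude, then every $H^i(\cB_V,M\otimes\cA)$ is almost finitely generated.
\item Assume \eqref{T}. Then $\RG(\cB_{V_m},\cA_m)$ lies in degrees $\leq2d+g$, with $H^{2d+g}\simeq V_m$. For a perfect complex $P$ on $\cB_V$, the multiplication of $\cA$ and the resulting trace give
\[
\RG(\cB_V,P^\vee\otimes\cA)[2d+g]\overset{\sim}{\to}\RHom_V(\RG(\cB_V,P\otimes\cA),V).
\]
\end{enumerate}
\end{prop}

\begin{proof}
For a totally disconnected $\Spa(A,A^+)$ over $Z^n$, we have the base change functor along $R^{(n)}\otimes V\to A^\circ/p$. By descent and Proposition \ref{prop:cover}, these functors define a monoidal functor
\[
\nu^*\colon D(\cB_V)^a\to\mathcal D(Y).
\]
Let $M$ be as in (1), and write $M^{(n)}$ for its value on $R^{(n)}\otimes V$. Tensoring with a dualizable object commutes with limits, so $\RG(Z^n,\nu^*M)=M^{(n)}\otimes\cA^{(n)}_1$. Hence
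\begin{equation}\label{eq:proj}
\RG(\cB_V,M\otimes\cA)=\RG(Y,\nu^*M),
\end{equation}
compatibly with cup products.

Let $N(M)=\RG(\Fl,\nu^*M)$. Computing it on a hypercovering by totally disconnected spaces, we see that it is the totalization of uniformly bounded below discrete complexes. So it is discrete and bounded below. The same holds for $N(M^\vee)$, since the dual of an object in degrees $\leq c$ lies in degrees $\geq-c$. By base change along the \v Cech nerve $\Fl\times K^\bullet$ of $\Fl\to Y$, the complex $\fm\otimes N(M)$ is a complex of smooth $V[K]$-modules, and
\begin{equation}\label{eq:CL}
\RG(Y,\nu^*M)=\RG(K,N(M)).
\end{equation}

By \eqref{eq:mann}, $N=N(M)$ is dualizable in $D(V)^a$, with dual $N(M^\vee)[2d]$. Let $\epsilon\in\fm$. Then $\epsilon$ times the coevaluation is an actual class in $H^0(N\otimes N^\vee)$. Since $N$ is a filtered colimit of perfect complexes, this class comes from $Q\otimes N^\vee$ for some perfect $Q\to N$. So $\epsilon\cdot\mathrm{id}_N$ factors through $Q$ in the almost category. As $V$ is a coherent ring, every $H^i(N)$ is almost finitely generated. Now the finiteness in (1) follows from \eqref{eq:proj}, \eqref{eq:CL} and Lemma \ref{lem:laz} (1).

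The group $K$ acts trivially on $H^0(\Fl,\Z/p^m)$ and $H^{2d}(\Fl,\Z/p^m)$, both of which are $\Z/p^m$. The Cartan--Leray spectral sequence and the primitive comparison theorem therefore give the assertions about $H^0$ and $H^{2d+g}$. They also give a $K$-equivariant trace $N(\cO)\to V[-2d]$, obtained by truncation. The trace which underlies \eqref{eq:mann} is also an isomorphism on $H^{2d}$, as it is dual to the unit $V\to N(\cO)$. So the two traces differ by an automorphism of $V$ in the almost category. Hence the equivariant pairing $N(P)\otimes N(P^\vee)[2d]\to V$ is almost perfect, and Lemma \ref{lem:laz} (2) completes the proof.
\end{proof}

\section{Finiteness and duality}\label{sec:main}

\subsection{Finiteness}

\begin{thm}\label{thm:finite}
For a perfect complex $P$ on $\cB_k$ (resp.\ on $\cB$), every cohomology group of $P$ is finitely generated over $k$ (resp.\ over $W$). Moreover $H^0(\cB_k,\cO)=k$.
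\end{thm}

\begin{proof}
Let $\cI$ be the fiber of the unit $\cO\to\cA$ in $D(\cB_V)^a$. By Proposition \ref{prop:A}, it is dualizable, with Tor-amplitude in $[1,d+1]$. Let $P$ be a perfect complex on $\cB_k$ with Tor-amplitude in degrees $\geq c$, and put $M_n=P_V\otimes\cI^{\otimes n}$. We have exact triangles
\[
M_{n+1}\to M_n\to M_n\otimes\cA.
\]
The cohomology groups of the third term are almost finitely generated by Proposition \ref{prop:Y} (1). Also $M_n$ lies in degrees $\geq c+n$, so $H^i(\cB_V,M_n)$ is almost zero for $n>i-c$. By descending induction on $n$, the module
\[
H^i(\cB_V,M_0)=H^i(\cB_k,P)\otimes_kV
\]
is almost finitely generated. A free $V$-module with this property has finite rank, so $H^i(\cB_k,P)$ has finite dimension. For $P=\cO$, the first triangle shows that $H^0(\cB_k,\cO)\otimes V$ almost injects into $H^0(\cB_V,\cA)=V$. The constants already map onto it, so $H^0(\cB_k,\cO)=k$.

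For a perfect complex $P$ on $\cB$, the module $H^i(\cB,P)$ is derived $p$-complete, and its reduction modulo $p$ embeds in $H^i(\cB_k,P_k)$. Hence it is finitely generated.
\end{proof}

\subsection{The dualizing complex of the special fiber}

In the rest of this section we assume \eqref{T}. By Proposition \ref{prop:cd} and Lemma \ref{lem:gen}, the functor $\RG(\cB_k,-)$ has a right adjoint. Let $D\in D(\cB_k)$ be its value on $k$, so that
\[
\RHom(M,D)=\RG(\cB_k,M)^\vee\qquad(M\in D(\cB_k)).
\]
Put $D_V=D\otimes_kV$. We then have
\begin{equation}\label{eq:DV}
\RHom(M,D_V)=\RHom_V(\RG(\cB_V,M),V)\qquad(M\in D(\cB_V)).
\end{equation}
Indeed, both sides turn colimits into limits. By Lemma \ref{lem:gen}, it suffices to treat $M=P_V$ with $P$ perfect, and this case follows from Theorem \ref{thm:finite}.

\begin{lem}\label{lem:theta}
There is an isomorphism $\theta\colon\cA[2d+g]\overset{\sim}{\to}\cA^\vee\otimes D_V$ in $D(\cB_V)^a$.
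\end{lem}

\begin{proof}
By \eqref{eq:DV}, the trace of Proposition \ref{prop:Y} (2) corresponds to a map $\cA[2d+g]\to D_V$. Composing it with the multiplication of $\cA$ and using that $\cA$ is dualizable, we obtain $\theta$. For a perfect complex $P$ on $\cB_k$, the map $\RG(\cB_V,P_V^\vee\otimes\theta)$ is the almost isomorphism of Proposition \ref{prop:Y} (2), again by \eqref{eq:DV}. Now apply Lemma \ref{lem:gen} to $\fm\otimes\mathrm{Cone}(\theta)$.
\end{proof}

\begin{thm}\label{thm:dualk}
We have $D\simeq\Omega^d[e]$. In other words, $H^e(\cB_k,\Omega^d)\simeq k$, and this trace induces
\[
\RHom(M,\Omega^d[e])\overset{\sim}{\to}\RG(\cB_k,M)^\vee
\]
for every $M\in D(\cB_k)$.
\end{thm}

\begin{proof}
Put $V'=\cO_C/(p/\varpi)$, so that $\varpi V\simeq V'$. Since $p$ is odd, $V'$ is not almost zero. Hence a $k$-vector space $Q$ vanishes as soon as $Q\otimes_kV'$ is almost zero.

\textit{Step 1.} We show that $D$ is concentrated in degree $-e$. Pull $\theta$ back along $u$ and apply the functor $\varpi H^i(-)$. It kills the summands $\cJ[2d+g]$ and $\cJ^\vee\otimes u^*D$ given by Proposition \ref{prop:A} (1). What remains is an almost isomorphism
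\[
{\textstyle\bigwedge^{i+2d+g}}(R/p)^{\oplus d}\otimes_kV'\simeq\bigoplus_{j=0}^dH^{i+j}(u^*D)^{\oplus\binom dj}\otimes_kV'.
\]
The left hand side vanishes unless $-e-d\leq i\leq-e$. If $H^n(u^*D)\neq0$, then the right hand side is not almost zero for $i=n$ and for $i=n-d$. This forces $n=-e$. So $D=\cN[e]$ for a quasi-coherent sheaf $\cN$.

\textit{Step 2.} The dual of the unit gives a map $\cA^\vee\otimes D_V\to D_V$. By Step 1 and Proposition \ref{prop:A} (1), it induces an almost isomorphism on $\varpi\cH^{-e}$. Together with $\theta$ and Proposition \ref{prop:A} (3), this yields almost isomorphisms of sheaves on $\cB_V$:
\begin{equation}\label{eq:ON}
\Omega^d\otimes_kV'\simeq\varpi\cH^d(\cA)\simeq\varpi\cH^{-e}(\cA^\vee\otimes D_V)\simeq\cN\otimes_kV'.
\end{equation}

\textit{Step 3.} We remove $V'$ from \eqref{eq:ON}. There are $V'$-linear maps of sheaves
\[
\alpha\colon\Omega^d\otimes V'\to\cN\otimes V',\qquad\beta\colon\cN\otimes V'\to\Omega^d\otimes V'
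\]
such that $\alpha\beta$ is multiplication by a nonzero element $\epsilon\in V'$. Since $\Omega^d$ is coherent, $\alpha$ is a finite sum $\sum_j\alpha_j\otimes v_j$ with $\alpha_j\colon\Omega^d\to\cN$ and $v_j\in V'$. Choose a $k$-linear form $\ell$ on $V'$ with $\ell(\epsilon)=1$, and define $\beta_j\colon\cN\to\Omega^d$ by $\beta_j(x)=(1\otimes\ell)\beta(x\otimes v_j)$. Applying $1\otimes\ell$ to the equality $\alpha\beta(x\otimes1)=x\otimes\epsilon$ gives $\sum_j\alpha_j\beta_j=\mathrm{id}_{\cN}$.

Thus $\cN$ is a direct summand of a finite sum of copies of $\Omega^d$. Since $\End(\Omega^d)=k$ by Theorem \ref{thm:finite}, we have $\cN\simeq(\Omega^d)^{\oplus s}$ for some $s$. Applying $\Hom(\Omega^d,-)$ to \eqref{eq:ON}, we see that $V'^{\oplus s}$ is almost isomorphic to $V'$. Taking first and second exterior powers gives $s=1$.
\end{proof}

\subsection{Duality over $W$}

\begin{thm}\label{thm:dualW}
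The complex $\RG(\cB,\Omega^d)$ lies in degrees $\leq e$, and $H^e(\cB,\Omega^d)\simeq W$. For every perfect complex $P$ on $\cB$, this trace induces
\[
\RG(\cB,P^\vee\otimes\Omega^d)[e]\overset{\sim}{\to}\RHom_W(\RG(\cB,P),W).
\]
\end{thm}

\begin{proof}
By Theorem \ref{thm:finite} and Proposition \ref{prop:cd}, $\RG(\cB,P)$ is a perfect complex of $W$-modules, with reduction $\RG(\cB_k,P_k)$. For $P=\Omega^d$, it lies in degrees $\leq e$, and $Q=H^e(\cB,\Omega^d)$ satisfies $Q/p\simeq k$ by Theorem \ref{thm:dualk}. So $Q$ is cyclic.

We show that $Q$ is not torsion. The object $\cA_m$ lies in degrees $\leq d$, and the cohomological dimension is at most $e$. By Proposition \ref{prop:Y} (2), we thus have almost isomorphisms
\[
H^e(\cB_{V_m},\cH^d(\cA_m))\simeq H^{e+d}(\cB_{V_m},\cA_m)\simeq V_m.
\]
By Proposition \ref{prop:A} (3), the inclusion of $\varpi\cH^d(\cA_m)$ induces a map $Q\otimes_W\varpi V_m\to V_m$ in the almost category whose cokernel is killed by $\varpi$. If $p^sQ=0$, then $p^s\varpi$ almost kills $V_m$ for all $m$, which is absurd. Hence $Q\simeq W$.

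The reduction of this trace modulo $p$ is a nonzero multiple of the trace in Theorem \ref{thm:dualk}. So the map in the statement is an isomorphism modulo $p$, and therefore an isomorphism.
\end{proof}

This completes the proof of Theorem \ref{intro:main}.

\section{Applications}\label{sec:app}

We assume \eqref{T} throughout this section.

\subsection{A Lefschetz theorem}

Let $\cZ\subset\cB_k$ be a closed substack with ideal $\cI_\cZ$ and open complement $\cU$. For a vector bundle $\cE$ on $\cB_k$, the cohomology of the formal completion along $\cZ$ is
\[
\RG(\widehat\cB_\cZ,\cE)=R\varprojlim_n\RG(\cB_k,\cE/\cI_\cZ^n\cE).
\]

\begin{prop}\label{prop:tri}
There is an exact triangle
\[
\RG(\cU,\cE^\vee\otimes\Omega^d)^\vee[-e]\to\RG(\cB_k,\cE)\to\RG(\widehat\cB_\cZ,\cE).
\]
\end{prop}

\begin{proof}
Put $\cE'=\cE^\vee\otimes\Omega^d$. By Theorems \ref{thm:finite} and \ref{thm:dualk}, we have
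\[
\RG(\cB_k,\cE/\cI_\cZ^n\cE)=\RHom(\cO/\cI_\cZ^n,\cE')^\vee[-e].
\]
The ideal $\cI_\cZ$ comes from a noetherian stack by flat pullback, so $\varinjlim_n\RHom(\cO/\cI_\cZ^n,\cE')$ is the cohomology with supports $\RG_\cZ(\cB_k,\cE')$. Now dualize the triangle $\RG_\cZ(\cB_k,\cE')\to\RG(\cB_k,\cE')\to\RG(\cU,\cE')$.
\end{proof}

\begin{cor}\label{cor:lef}
The map $H^i(\cB_k,\cE)\to H^i(\widehat\cB_\cZ,\cE)$ is bijective for $i\leq\delta(\cU)-2$ and injective for $i=\delta(\cU)-1$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:cd}, the first term of the triangle lies in degrees $\geq\delta(\cU)$.
\end{proof}

This applies to every closed union of Newton strata, and in particular to the basic locus. These loci come from $\cB_{n_0,k}$ by Lemma \ref{lem:det}.

\subsection{The Morava stabilizer group}

Let $\cB=\cB^{h,1}$ and $p>h+1$. Then $d=h-1$ and $\Omega^d=\omega^d\otimes\det\omega_{X^\vee}$.

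We recall some standard facts; see \cite[Chapter II]{HT} and \cite{Go}. Let $\cB^{\geq t}\subset\cB_k$ be the closed substack where the formal group has height at least $t$, for $1\leq t\leq h$. For $t<h$, the substack $\cB^{\geq t+1}$ is the zero locus of a section $v_t$ of $\omega^{p^t-1}$ on $\cB^{\geq t}$. At a point of height $t$, the sections $v_1,\dotsc,v_{t-1}$ are part of a regular system of parameters of the deformation ring. So $v_t$ is a nonzerodivisor, and the stratum $\cB^{\geq t}\setminus\cB^{\geq t+1}$ is reduced. Its only geometric point is
\[
X(t)=H\times(\Lambda\otimes\Q_p/\Z_p),
\]
where $H$ is the one-dimensional formal group of height $t$ and $\Lambda=\Z_p^{h-t}$. As in \eqref{eq:gerbe}, the stratum is $B\Aut X(t)$. The formal completion of $\cB$ along $\cB^{\geq h}$ is $[\Spf E_0/\Gamma]$.

\begin{lem}\label{lem:van}
For $1\leq t<h$ and $j\in\Z$, we have $\RG(\Aut X(t),\omega^j\otimes\Omega^d)=0$.
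\end{lem}

\begin{proof}
Put $r=h-t$. We have
\[
\Aut X(t)=(\Aut H\times\GL(\Lambda))\ltimes T_p(H\otimes\Lambda^\vee).
\]
Since $\omega_{X(t)}=\omega_H$ and $\omega_{X(t)^\vee}=\omega_{H^\vee}\oplus(\Lambda\otimes k)$, the last factor acts trivially on the fiber of $\omega^j\otimes\Omega^d$, and $\GL(\Lambda)$ acts by the determinant. By Lemma \ref{lem:Tate} and the Hochschild--Serre spectral sequence, it suffices to show that
\[
H^*\bigl(\GL_r(\Z_p),\ \det\Lambda\otimes{\textstyle\bigwedge^i}(\Lie H^\vee\otimes\Lambda)\bigr)=0\qquad\text{for all }i.
\]
We may replace $\GL_r(\Z_p)$ by its Iwahori subgroup $(\F_p^\times)^r\ltimes I_1$, whose index is prime to $p$. Here $I_1$ is the pro-$p$ Iwahori subgroup. Since $\dim\Lie H^\vee=t-1$, the coefficient module is then an iterated extension of characters of $(\F_p^\times)^r$ with exponents $(a_1,\dotsc,a_r)$ satisfying $1\leq a_l\leq t$.

As $p>r+1$, the group $I_1$ has a $p$-valuation invariant under $(\F_p^\times)^r$. The associated Lie algebra over $\F_p$ is isomorphic to $\mathfrak{gl}_r$ as a representation of $(\F_p^\times)^r$. There is an equivariant spectral sequence from its cohomology to $H^*(I_1,k)$; see \cite[Theorem 1.1]{So} and \cite[Section 4]{DL}. So every character in $H^*(I_1,k)$ occurs in $\bigwedge^*\mathfrak{gl}_r^\vee$. It therefore has exponents $(b_1,\dotsc,b_r)$ with $\sum b_l=0$ and $|b_l|\leq r-1$. Choose $l$ with $b_l\geq0$. Then
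\[
1\leq a_l+b_l\leq h-1<p-1.
\]
So the product of the two characters is nontrivial, and there are no invariants.
\end{proof}

\begin{thm}\label{thm:LT}
For every $j\in\Z$, the restriction $\RG(\cB^{h,1},\omega^j)\to\RG_{\mathrm{cts}}(\Gamma,E_{2j})$ is an isomorphism.
\end{thm}

\begin{proof}
Both sides are derived $p$-complete, so we may work modulo $p$. Let $\cU$ be the complement of $\cB^{\geq h}$ in $\cB_k$, and put
\[
M_{t,j}=\RG(\cU\cap\cB^{\geq t},\omega^j\otimes\Omega^d).
\]
By Proposition \ref{prop:tri}, it suffices to prove that $M_{1,j}=0$ for all $j$. We show that $M_{t,j}=0$ for all $j$ by descending induction on $t$. For $t=h$, the stack is empty. If the assertion holds for $t+1$, then $v_t\colon M_{t,j}\to M_{t,j+p^t-1}$ is an isomorphism for all $j$. So $M_{t,j}$ equals the colimit along these maps. This colimit is the cohomology of the locus where $v_t$ is invertible, namely $\RG(\Aut X(t),\omega^j\otimes\Omega^d)$. It vanishes by Lemma \ref{lem:van}.
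\end{proof}

\begin{rem}\label{rem:chromatic}
Theorems \ref{thm:finite} and \ref{thm:LT} show that $H^i_{\mathrm{cts}}(\Gamma,E_{2j})$ is finitely generated over $W$ for $p>h+1$; compare \cite{OA1}. Reducing modulo $(p,v_1,\dotsc,v_{t-1})$ and inverting $v_t$, we also get
\[
v_t^{-1}\bigoplus_jH^*_{\mathrm{cts}}\bigl(\Gamma,E_{2j}/(p,v_1,\dotsc,v_{t-1})\bigr)\simeq\bigoplus_jH^*(\Aut X(t),\omega^j)\qquad(1\leq t<h).
\]
This is an algebraic counterpart of the results on chromatic splitting in \cite{OA2} and \cite{BMR}.
\end{rem}

\subsection{Compact Shimura varieties}

Let $S$ be a smooth proper $k$-scheme with a map $\pi\colon S\to\cB_k$ such that $\pi^*\Omega\simeq\Omega^1_{S/k}$. Examples are the special fibers of proper integral canonical models; see \cite{IKY} and \cite{MY}. The complex $\pi_*\cO_S\in D(\cB_k)$ determines the cohomology of all automorphic vector bundles on $S$. It is self-dual in the following sense.

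\begin{cor}
We have $\underline{\RHom}(\pi_*\cO_S,\cO)\simeq\pi_*\cO_S[-g]$, where $\underline{\RHom}$ is the internal Hom of $D(\cB_k)$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:dualk}, the trace of $S$ corresponds to a map $\pi_*\cO_S\otimes\Omega^d[d]\to\Omega^d[e]$. Using the multiplication, we obtain $\pi_*\cO_S\to\underline{\RHom}(\pi_*\cO_S,\cO)[g]$. For a perfect complex $P$, apply $\RG(\cB_k,P^\vee\otimes\Omega^d[d]\otimes-)$. The result is the Serre duality isomorphism
\[
\RG(S,\pi^*P^\vee\otimes\Omega^d_{S/k})[d]\to\RG(S,\pi^*P)^\vee.
\]
We conclude by Lemma \ref{lem:gen}.
\end{proof}

\end{document}
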